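\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Ein}{Ein}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\X}{\mathcal X}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\Ha}{\mathcal H}
\newcommand{\mm}{\mathfrak m}
\newcommand{\ee}{\mathbf e}
\newcommand{\ff}{\mathbf f}

\title[$L^1$ Ricci curvature bounds under collapse]{A sharp criterion for $L^1$ Ricci curvature bounds on possibly collapsed spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
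\begin{abstract}
Yau's conjectured bound for the integral of scalar curvature under a lower Ricci bound is known to fail when the volume collapses. We prove it, with no assumption on volume, when the gap between the two largest Ricci eigenvalues is controlled by the third through a concave Dini modulus. It fails for every other concave modulus. In particular, lower bounds on the Ricci and Einstein tensors suffice. This extends Petrunin's theorem and covers all K\"ahler manifolds with a lower Ricci bound.
\end{abstract}
\maketitle

\section{Introduction}

Write $\lambda_1\le\dots\le\lambda_n$ for the eigenvalues of the Ricci tensor. We prove:

\begin{theorem}\label{main}
Let $n\ge3$ and let $\omega:[0,\infty)\to[0,\infty)$ be continuous, concave and nondecreasing. Consider the complete manifolds $(M^n,g)$ with
\begin{equation}\label{hyp}
\Ric\ge-g,\qquad
\frac{\lambda_n-\lambda_{n-1}}{\lambda_{n-1}+2}\le\omega\Big(\frac{\lambda_{n-2}+2}{\lambda_{n-1}+2}\Big).
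\end{equation}
\begin{enumerate}
\item[(a)] If $\int_0^1\omega(t)\,dt/t<\infty$, then for every $p\in M$ and $0<q\le1$,
\[
\int_{B(p,1)}|\Ric|^q\le C(n,\omega)\Vol(B(p,1))^{1-q}.
\]
\item[(b)] If $\int_0^1\omega(t)\,dt/t=\infty$, then $\int_{B(p,1)}|\Ric|$ is unbounded on this class.
\end{enumerate}
\end{theorem}

The exponent $1-q$ is attained by $S^2(\epsilon)\times\R^{n-2}$, and smoothed cones rule out $q>1$. Let $\Ein=\frac12\Scal g-\Ric$ be the Einstein tensor.

\begin{corollary}\label{cor}
If $(M^n,g)$ is complete, $n\ge3$, $\Ric\ge-g$ and $\Ein\ge-g$, then $\int_{B(p,1)}|\Ric|\le C(n)$. In particular, if $\Ric\ge0$ and $\Ein\ge0$, then $\int_{B(p,r)}\Scal\le C(n)r^{n-2}$ for all $r>0$.
\end{corollary}

Indeed, $\Ein\ge-g$ gives $\lambda_n-\lambda_{n-1}\le(n-2)\lambda_{n-2}+2$, so $\omega$ may be taken linear. The examples for (b) show that the first assertion becomes false if $\frac12$ is replaced by any larger number in the definition of $\Ein$.

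After a fixed rescaling, the corollary applies to K\"ahler manifolds with $\Ric\ge-g$, where $\lambda_n=\lambda_{n-1}$. It also applies if $\sum_{i=1}^{n-2}\sec(v,e_i)\ge-1$ for all orthonormal $v,e_1,\dots,e_{n-2}$. In that case $\sec(v,w)\le\Ric(v,v)+1$, so the full curvature tensor is bounded in $L^1$. In general \eqref{hyp} places no restriction on the Weyl tensor.

Yau \cite[Problem 9]{Yau} asked whether $\Ric\ge0$ alone bounds $r^{2-n}\int_{B(p,r)}\Scal$, and Naber \cite{Naber} formulated local versions. Petrunin \cite{Pet} proved the bound under a lower sectional curvature bound. Under a lower Ricci bound, Smith \cite{Smith} proved $\int_{B(p,1)}|\Ric|^q\le C\Vol(B(p,1))^{1-2q}$ for $q<1/2$, and Hu, Huang and Liu \cite{HHL} improved the exponent to $1-q$ in the same range. For $q=1$ and noncollapsed balls, the bound is due to Jiang and Liu \cite{JL} in the K\"ahler case, to Xu \cite{Xu} when $\Ric\ge0$, and to \cite{HHL} in general, with the sharp constant $C/\Vol(B(p,1))$. Collapsed counterexamples were found by Hao and Zhu \cite{HZ}, Xu \cite{Xu2} and Cheng \cite{Cheng}. We use Xu's noncollapsed theorem as an input.

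The proof studies harmonic maps $u$ to $\R^{n-2}$. The part of a ball on which $du$ stays nondegenerate carries a bounded amount of scalar curvature (lemma \ref{goodset}). In the examples for (b), $du$ degenerates slowly along a cone singularity of codimension two. We show that the flux of $|du|^2$ out of such a singularity is, up to summable errors, an integral of the Einstein tensor over a surrounding annulus. Under the Dini condition this stops the degeneration (lemma \ref{tail}). It remains to find enough maps $u$, although tangent cones of collapsed limits need not be metric cones. The following lemma permits a dimension reduction.

\begin{lemma}\label{line}
Let $X$ be an $\RCD(0,N)$ space with $N\ge3$. Outside a set of $\Ha^{N-2}$ measure zero, every tangent cone of $X$ contains a line.
\end{lemma}

Section 3 deduces the theorem from the lemmas, which are proved in section 4.

\section{Notation and Preliminaries}

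Put $m=n-2$ and $\mu=\Scal\,d\mathrm{vol}$. Let $V(x,r)$ be the volume of $B(x,r)$, let $V_0(r)$ be its Euclidean value, and put $\theta(x,r)=V(x,r)/V_0(r)$. A radius is \emph{dyadic} if it is an integer power of $2$. A measure $\nu$ is \emph{Frostman} if $\nu(B(x,r))\le r^m$ for all balls.

The function $\Omega(a,b)=b\,\omega(a/b)$, extended continuously to $b=0$, is homogeneous, concave, and nondecreasing in each variable. Thus $\sum\Omega(a_i,b_i)\le\Omega(\sum a_i,\sum b_i)$, and likewise for integrals. The scale invariant form of \eqref{hyp} is
\begin{equation}\tag{H}
\Ric\ge0,\qquad\lambda_n-\lambda_{n-1}\le\Omega(\lambda_{n-2},\lambda_{n-1}).
\end{equation}
It implies $\Scal\le C\lambda_{n-1}$. Except in the proof of (b), we assume the Dini condition and, after enlarging $\omega$, that $\omega(t)\ge\sqrt t$.

\subsection*{Known results}
We use the following.

(A) \cite[Theorems 1.1 and 1.2]{Xu}. If $M$ is complete, $\Ric\ge0$ on $B(x,2r)$ and $\theta(x,r)\ge v>0$, then
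\[
\mu(B(x,r))\le C(n,v)r^m,\qquad \mu(B(x,r/2))\le C(n,v)r^m(1-\theta(x,r)).
\]

(B) Limits are pointed measured Gromov--Hausdorff limits with normalized measures. An $\RCD(0,N)$ space containing a line splits as $\R\times X'$, where $X'$ is $\RCD(0,N-1)$ or a point \cite{Gigli}. Similarly, $k$ harmonic functions with orthonormal gradients split off $\R^k$ \cite{ABS}. Almost every point has a unique, Euclidean, tangent cone \cite{MN}. If that cone is $\R$, the space is an interval or a circle \cite{KL}. Collapsed limits of $n$-manifolds have dimension at most $n-1$. In noncollapsed limits the volumes converge and half-spaces do not occur \cite{CC}. Functions bounded in $W^{1,2}$, with Laplacians bounded in $L^2$, subconverge strongly in $W^{1,2}_{loc}$. Harmonic functions on a limit ball are, on smaller balls, limits of harmonic functions \cite{AH}.

(C) If $\phi$ is harmonic on an open subset of an $\RCD(0,N)$ space, $N\ge3$, then $|\nabla\phi|^{(N-2)/(N-1)}$ lies in $W^{1,2}_{loc}$ and is subharmonic \cite[Theorem 3.4]{GV}. (Subharmonicity at this exponent follows from that for larger exponents.) For its use with Green functions on manifolds see \cite{CM}.

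(D) We freely use doubling, the Poincar\'e, Sobolev and weak Harnack inequalities, gradient and Green function estimates, and cutoffs with bounded Laplacian. Their constants do not depend on volume. If $\Ric\ge0$ on $B(y,4r)$, $B(y,2r)\ne M$ and $\phi\in W^{1,2}_0(B(y,r))$, Stampacchia's truncation argument gives
\begin{equation}\label{L1}
\int(|\phi|+r|\nabla\phi|)\le Cr^2|\Delta\phi|(B(y,r)).
\end{equation}
Let $d_y=d(y,\cdot)$. On balls about $y$ where $\Ric\ge0$, the measure $\pi_y=n-\frac12\Delta d_y^2$ is nonnegative. For a Lipschitz function $\phi$ whose Laplacian is a measure, put $I_s(\phi)=V_0(s)^{-1}\int_{B(y,s)}\phi$. Integration by parts gives, for almost every $s$,
\begin{equation}\label{mean}
sV_0(s)\frac{d}{ds}I_s(\phi)=\frac12\int_{B(y,s)}(s^2-d_y^2)\Delta\phi-\int_{B(y,s)}\phi\,d\pi_y .
\end{equation}
Taking $\phi=1$ yields $\pi_y(B(y,s))\le Cs^n(\theta(y,s)-\theta(y,2s))$. See \cite[Section 2]{Xu} for these facts.

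\subsection*{Charts}
Let $\X$ be the class of limits of complete manifolds $(M_i^n,p_i)$ such that $\Ric\ge-o(1)$, (H) holds on $B(p_i,R_i)$ with $R_i\to\infty$, and $V(p_i,1)\to0$. It consists of $\RCD(0,n)$ spaces and is closed under rescaling, change of base point and limits.

A small $\delta=\delta(n,\omega)$ will be fixed in section 4. A \emph{chart} on $B(p,1)$ is a nonconstant harmonic map $u$ from a neighborhood of $\bar B(p,1/\delta)$ to $\R^m$ with $\sup|du|<1$ in operator norm. The ambient space must either belong to $\X$, or be a complete manifold with $\Ric\ge-\delta^2g$ which satisfies (H) on this neighborhood. Charts on smaller balls are defined by rescaling. Put
\[
\gamma_{ab}=\langle\nabla u^a,\nabla u^b\rangle,\qquad h=m-\tr\gamma,\qquad h(x,r)=\fint_{B(x,r)}h.
\]
Then $h$ is superharmonic and $0\le I-\gamma\le hI$. On a manifold, let $r(x)$ be the largest dyadic $r\le1$ with $\theta(x,r)>\delta$. On a space in $\X$, let $r(x)=0$. The nondegenerate set of the chart is
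\[
G(u)=\{x\in B(p,1):h(x,r)\le\delta\text{ for all dyadic }r\in(r(x),1]\}.
\]

\begin{lemma}\label{tail}
There are $\delta'>0$ and a function $\Psi$ with $\Psi(0^+)=0$, depending only on $n,\omega$, such that for every chart, every Frostman measure $\nu$ and every dyadic $\sigma\le1$,
\[
\nu\{x\in B(p,1)\setminus G(u):h(x,\sigma)<\delta'\}\le\Psi(\sigma).
\]
\end{lemma}

\begin{lemma}\label{goodset}
Every chart on a unit ball of a manifold satisfies $\mu(G(u))\le C(n,\omega)$.
\end{lemma}

\begin{lemma}\label{example}
If $\omega$ fails the Dini condition, there are complete $3$-manifolds $M_i$ and compact sets $W_i\subset M_i$ of bounded diameter such that \textup{(H)} holds on $W_i$, the curvature is uniformly bounded off $W_i$, and $\mu(W_i)\to\infty$.
\end{lemma}

\section{Proof of theorem \ref{main} assuming lemmas \ref{line}, \ref{tail}, \ref{goodset}, \ref{example}}

For (b), take $M_i\times\R^{n-3}$ from lemma \ref{example} and multiply the metrics by a fixed large constant. Since $\Omega$ is monotone and $\omega(1)>0$, \eqref{hyp} then holds everywhere. A bounded number of unit balls cover $W_i\times[0,1]^{n-3}$, which proves (b).

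By H\"older's inequality it suffices to prove (a) for $q=1$.

\emph{Step 1: reduction to \textup{(H)}.} As in \cite{HHL}, put the metric $dt^2+\varphi(t)^2g$ on $\R\times M$, where $\varphi>0$ equals $\cos2t$ near $0$ and is constant outside a compact set. Its Ricci curvature is at least $-C(n)$. For $|t|\le t_0(n)$ its Ricci eigenvalues are $4n$ and
\[
\lambda_i\cos^{-2}2t+4-4(n-1)\tan^22t\ \ge\ \lambda_i+2.
\]
On this slab the scalar curvature dominates $|\Ric_g|$, and (H) holds in dimension $n+1$ with the modulus $2\omega(t)+4n\sqrt t$. By rescaling and covering, it is therefore enough to rule out the following, in every dimension and for every Dini modulus: a sequence with $\Ric\ge-o(1)$, with (H) on $B(p_i,R_i)$, $R_i\to\infty$, and with $\mu_i(B(p_i,1))\to\infty$.

Given such a sequence, choose a ball realizing half the supremum of $r^{-m}\mu_i(B(x,r))$ over $d(x,p_i)+4r\le4$. Rescale it and rename it $B(p_i,1)$. Then $\Theta_i=\mu_i(B(p_i,1))\to\infty$, and $\nu_i=c\,\Theta_i^{-1}\mu_i|_{B(p_i,1)}$ is Frostman for some $c=c(n)>0$. By (A), $V(p_i,1)\to0$. A subsequence therefore converges to some $X\in\X$ carrying a nonzero Frostman measure $\nu=\lim\nu_i$.

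\emph{Step 2: the degenerate set.} Let $u$ be a harmonic map to $\R^m$ defined near a point $x\in X\in\X$. Each $|\nabla(\xi\cdot u)|^2$ is locally bounded and subharmonic. By the weak Harnack inequality, its averages and its suprema over $B(x,r)$ have the same limit as $r\to0$. So $\gamma(x)=\lim_{r\to0}\fint_{B(x,r)}\gamma$ exists. Let $Z(X)$ be the set of $x$ such that $\gamma(x)$ is singular for every such $u$. It is disjoint from $G(u)$ for every chart.

If $x\notin Z(X)$, normalize $u$ so that $\gamma(x)=(1-\epsilon)I$ with $m\epsilon<\delta'$. Then $u$ is a chart on all small balls containing $x$, and $\lim_{r\to0}h(x,r)<\delta'$. By the gradient estimate, these properties survive uniformly small harmonic perturbations. By separability, $X\setminus Z(X)$ is thus a countable union of sets
\[
A_u=\{x\in B:\lim_{r\to0}h(x,r)<\delta'\},\qquad u\text{ a chart on a ball }B.
\]

Suppose that $(X_i,\nu_i)\to(X,\nu)$ and that one of the following holds:
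\begin{enumerate}
\item[(i)] this is the sequence of step 1;
\item[(ii)] $X_i\in\X$, and $\nu_i$ is a Frostman measure concentrated on $Z(X_i)$.
\end{enumerate}
We claim that $\nu$ is concentrated on $Z(X)$. Approximate a chart $u$ on $X$ by harmonic maps $u_i$. Strong convergence of the gradients and the mean value inequality give $\sup|du_i|<1$, so $u_i$ is a chart for large $i$. In both cases $\nu_i(G(u_i))\to0$; in case (i) this is lemma \ref{goodset}. Averages over balls converge. Hence lemma \ref{tail} gives, after rescaling $B$ to unit size,
\[
\nu\{x\in B:h(x,\sigma)<\delta'\}\le\liminf_i\nu_i\{x\in B_i:h_i(x,\sigma)<\delta'\}\le\Psi(\sigma).
\]
Letting $\sigma\to0$ gives $\nu(A_u)=0$, which proves the claim.

\emph{Step 3: dimension reduction.} By case (i), some $X\in\X$ has a nonzero Frostman measure concentrated on $Z(X)$. Choose such a space $X=\R^j\times X'$ with $j$ maximal. Since $Z(X)\neq\emptyset$, we have $j<m$. Lemma \ref{line} applies to $X'$ with $N=n-j\ge3$. So at $\Ha^m$-almost every point of $X$, all tangent cones split off $\R^{j+1}$.

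The set $Z(X)$ contains a compact set of positive $\Ha^m$ measure, and hence one of finite positive measure \cite[Theorem 8.19]{Mat}. The upper $m$-density of the latter is positive and finite almost everywhere on it. Restricting $\Ha^m$ to a further subset and multiplying by a constant, we obtain a nonzero Frostman measure on $Z(X)$ with positive upper density almost everywhere. Blow up at a typical point along radii realizing this density. By case (ii), the limit contradicts the maximality of $j$. \qed

\section{Proofs of lemmas \ref{line}, \ref{tail}, \ref{goodset}, \ref{example}}

\subsection{Proof of lemma \ref{line}}
Let $\mm$ be the reference measure and put $\beta=(N-2)/(N-1)$. We may assume that $X$ is not a point. Fix $\epsilon>0$. Call $B(x,r)$ \emph{unsplit} if $(X,d/r,x)$ has pointed Gromov--Hausdorff distance greater than $\epsilon$ from the $\RCD(0,N)$ spaces that contain a line. Let $S$ be the Borel set of centers of arbitrarily small unsplit balls. We must show that $\Ha^{N-2}(S)=0$.

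There are $K\ge10$ and $c>0$ with the following property. If $B(x,r)$ is unsplit, $\phi$ and $H$ are harmonic on $B(x,Kr)$, and $|\nabla\phi|^\beta\le H$ there, then
\begin{equation}\label{kill}
\int_{B(x,r)}|\nabla\phi|^\beta\le(1-c)\int_{B(x,r)}H.
\end{equation}
Otherwise, take counterexamples with $K\to\infty$, $c\to0$, $r=1$ and $H(x)=1$. The gradient estimate gives $H\to1$ locally uniformly. By (C) and the weak Harnack inequality, $H-|\nabla\phi|^\beta\to0$ in $L^1_{loc}$. The limit has a harmonic function with unit gradient, so it contains a line, a contradiction.

By (B), $\mm(S)=0$. By Vitali's covering lemma, the points of $S$ with $\limsup_{s\to0}\mm(B(x,s))/s>0$ then form an $\Ha^1$-null set. So it suffices to show that $\Ha^{N-2}(S\cap B(p,s))=0$ for small $s$ whenever $\mm(B(p,s))=o(s)$.

Fix $R$ with $B(p,8R)\ne X$. For $x\in B(p,s)$, let $G_x$ be the Dirichlet Green function of $B(p,4R)$ and put $w_x=|\nabla G_x|^\beta$. On $B(p,2R)\setminus B(p,R/2)$ we have $w_x\le C_0$, independently of $x$ and of small $s$. Since $G_x$ has unit flux, $|\nabla G_x|$ has integral at least $s$ over $B(p,3s)\setminus B(p,2s)$. Its supremum there tends to infinity as $s\to0$. By the mean value inequality we can fix $s$ so that
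\[
\fint_Tw_x\ge2C_0\quad\text{for all }x\in B(p,s),\qquad T=B(p,4s)\setminus B(p,3s/2).
\]
On $B(x,r)\setminus B(x,r/2)$ the Green function and gradient estimates give
\[
w_x\le C\Big(\frac1r\int_{r/4}^{8R}\frac{t\,dt}{\mm(B(x,t))}\Big)^\beta=:\frac1{k(x,r)}.
\]
By Bishop--Gromov, $k(x,r)\ge c\,r^{N-2}$. Moreover $k(x,r)/r^{N-2}\to\infty$ as $r\to0$ if $\vartheta(x):=\lim_{t\to0}\mm(B(x,t))/t^N$ is infinite.

Let $O\subset B(p,3s/2)$ be open, and let $\psi_O$ be its capacitary potential in $B(p,2R)$. Take finitely many unsplit balls $B_i=B(x_i,r_i)$, with $x_i\in B(p,s)$, such that the balls $2KB_i$ are disjoint and lie in $O$. Put
\[
k_i=k(x_i,r_i),\qquad W=\sum k_iw_{x_i},\qquad U=B(p,R)\setminus\bigcup\tfrac12\bar B_i,
\]
and let $L$ be the essential supremum of $W$ on $U$. Then $L\ge2C_0\sum k_i$, whereas $W\le C_0\sum k_i$ near $\partial B(p,R)$. By the maximum principle, $L$ is the supremum over $U\cap B_i$ for some $i$.

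The function $W'=W-k_iw_{x_i}$ is subharmonic on $2KB_i$, and its harmonic replacement in $KB_i$ is at most $L$. Applying \eqref{kill} to each summand gives $\fint_{B_i}W'\le(1-c)L$. By the weak Harnack inequality, $W'\le(1-c')L$ on $B_i$. Hence $L\le1+(1-c')L$, so $L\le1/c'$. The maximum principle now gives $W\le L\psi_O+C_0\sum k_i$ on $U$. Averaging over $T$, we find
\[
\sum k_i\le C\int\psi_O .
\]

By Vitali's lemma, every $A\subset S\cap B(p,s)$ satisfies $\Ha^{N-2}(A)\le C\inf_{O\supset A}\int\psi_O<\infty$, and $\Ha^{N-2}(A\cap\{\vartheta=\infty\})=0$. It remains to treat compact $A$ on which $\vartheta$ is bounded. Cover $A$ by small balls centered on it with $\sum r_i^{N-2}$ bounded. The maximum of the corresponding cutoffs has bounded energy, and the measure of its support tends to zero with the radii. By Mazur's lemma $A$ has zero capacity, so the infimum above vanishes. \qed

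\subsection{The geometry of a chart}
Let $u$ be a chart on $B(p,1)$ in a manifold. Constants $K_0,\sigma_0,\kappa_0,c_0,\delta$ will be fixed in this order. Until the proof of lemma \ref{goodset}, the constants $C,c$ do not depend on $\delta$. Put
\[
\ee=\tfrac12\Delta\tr\gamma=\sum_a\big(|\nabla^2u^a|^2+\Ric(\nabla u^a,\nabla u^a)\big),\qquad e(x,r)=r^2\fint_{B(x,r)}\ee .
\]
The weak Harnack inequality and a cutoff give
\begin{equation}\label{up}
h(y,s)\le Ch(x,r)\ \text{ if }B(x,r)\subset B(y,s),\qquad e(x,r)\le Ch(x,r).
\end{equation}
Let $\gamma_s$ be the harmonic replacement of $\gamma$ in $B(x,s)$. Since $|\Delta\gamma|\le C\ee$, \eqref{L1} bounds the mean of $|\gamma-\gamma_s|+s|\nabla(\gamma-\gamma_s)|$ by $Ce(x,s)$. The harmonic function $\gamma_{s/2}-\gamma_s$ then obeys the same bound pointwise on $B(x,s/4)$. Telescoping over dyadic radii gives
\begin{align}
h(x,r)&\le Ch(x,\sigma)+C\sum_{r<s\le\sigma}e(x,s),\label{wolff}\\
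r\fint_{B(x,10r)}|\nabla\gamma|&\le Cr+C\sum_{r\le s\le1}\frac rs\,e(x,40s).\label{grad}
\end{align}

Call $(x,r)$ \emph{good} if $x\in B(p,\delta^{-1/4})$, $r\le\delta^{-1/2}$, and $h(x,s)+\theta(x,s)\le\delta^{1/2}$ for $r\le s\le\delta^{-1/2}$. By (B), good pairs with $\delta\to0$, rescaled to $r=1$, subconverge to a \emph{model} $\R^m\times Y$, with $u-u(x)$ converging to the projection. Here $Y$ is $\RCD(0,2)$ and has dimension at most one. So it is a point, a circle, or a possibly unbounded closed interval with a concave density.

Call a good pair $(x,r)$ \emph{interior} if there are points $y^\pm$ with
\[
|u(y^\pm)-u(x)|<r/100,\qquad d(x,y^\pm)<1.01r,\qquad d(y^+,y^-)>1.99r,
\]
and \emph{core} otherwise. In a model, let $\iota(x)$ be the supremum of the half-lengths of minimizing segments of $Y$ centered at the projection of $x$. Limits of interior pairs have $\iota(x)\ge3r/4$. Limits of core pairs have $\iota(x)\le r$.

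\begin{lemma}\label{geom}
There is $K_0(n)\ge10$ such that, for small $\delta$, good pairs with dyadic radii have these properties.
\begin{enumerate}
\item[(a)] If $(x,r)$ is core, so is $(x,2r)$.
\item[(b)] If $r\le s$ and $(x,s)$ is interior, then $\theta(x,r)\ge c(s/r)^{1/2}\theta(x,s)$.
\item[(c)] There are no three core pairs $(x_i,r_i)$ such that the balls $\bar B(u(x_i),r_i)$ have a common point and $d(x_i,x_j)>K_0\max(r_i,r_j)$ for $i\ne j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from the bounds on $\iota$. If $(x,s)$ is interior and $s/r\to\infty$, the model at scale $r$ is $\R^{m+1}$ with Lebesgue measure, so $\theta(x,r/2)/\theta(x,r)\to2$. Iteration gives (b).

Suppose that (c) fails with $K_0\to\infty$ and $\delta\to0$. Let $d=d(x_1,x_2)$ be the smallest of the three distances. In the model at scale $d$, the points $x_1,x_2$ lie in one fiber and have $\iota=0$ by (a). So $Y=[0,1]$ and they are its endpoints. If $d(x_1,x_3)/d$ stays bounded, $x_3$ gives a third endpoint, which is absurd. Otherwise consider
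\[
w(s)=s^{-1}\sup_{y\in B(x_1,s)}\big(d(x_1,y)-|u(y)-u(x_1)|\big).
\]
In any model $w(s)=\min(1,\ell/s)$ for a constant $\ell\in[0,\infty]$. Thus $w(4d)\to1/4$, and $w(s)\le1/2$ implies $w(2s)\le1/4+o(1)$, uniformly in $s$. By induction $w(2^kd)\le1/4+o(1)$ at all good scales with $k\ge2$. But $w(s)\ge1/2-o(1)$ for $d(x_1,x_3)<s\le2d(x_1,x_3)$, a contradiction.
\end{proof}

Put $K=1000K_0$, $v=\theta(p,1)$, and $t_j=2^jv$ for $j\ge0$. For dyadic $r\le1$, call $(y,r)$ \emph{admissible} if $y\in B(p,1)$, $r>r(y)$, and $h(y,s)\le\delta$ for all dyadic $s\in[r,1]$. Define
\[
D_r^j=\bigcup\{\bar B(y,4Kr):(y,r)\text{ admissible},\ \theta(y,r)\le t_j\},\qquad D_r=\bigcup_jD_r^j.
\]
The $2Kr$-neighborhood of $D_{r/2}^j$ lies in $D_r^j$. Each pair considered below has a bounded dilate containing an admissible ball. By \eqref{up} it has $h+\theta\le C\delta$ at its own and larger scales, so it is good.

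Choose a maximal $r$-separated subset of $\{x\in D_r:(x,r)\text{ is core}\}$, and let $\T_r$ be the set of corresponding pairs $Q=(x,r)$. Let $\T_r^j$ consist of those with $x\in D^j_r$. Write $\T$ and $\T^j$ for the unions over $r$; they are finite. Call $Q\in\T^j$ \emph{$j$-terminal} if $x\notin D^j_{r/2}$. Put
\begin{gather*}
B_Q=B(x,Kr),\qquad\theta_Q=\theta(x,r),\qquad e_Q=e(x,Kr),\qquad\E_Q=\int_{B_Q}\ee,\\
\kappa_Q=\min_{y\in\bar B(x,K_0r)}\Big(1-\frac{\theta(y,8Kr)}{\theta(y,r)}\Big).
\end{gather*}
By doubling,
\begin{equation}\label{weights}
\E_Q\asymp r^m\theta_Qe_Q,\qquad\sum_{j:\,Q\in\T^j}t_j^{-1}\asymp\theta_Q^{-1}.
\end{equation}

\begin{lemma}\label{pack}
At most $C(s/r)^m$ members of $\T_r$ are centered in a given ball of radius $s\ge r$. The balls $B_Q$ with $Q$ $j$-terminal have bounded overlap, and
\[
\sum_{Q\ j\text{-terminal}}r^m\le C,\qquad\sum_{Q\in\T^j}r^m\theta_Q^q\kappa_Q\le C\min(1,t_j)^q\quad(q=\tfrac12,1).
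\]
\end{lemma}

\begin{proof}
Fix $z\in\R^m$ and consider the $Q\in\T$ with $|u(x)-z|\le r$. Let $y_1$ be the center of a smallest one. Let $y_2$ be the center of a smallest one with $d(x,y_1)>K_0r$, if there is any. By lemma \ref{geom}(c), each of these $Q$ has $y_1$ or $y_2$ in $\bar B(x,K_0r)$. So there are at most $C$ of each radius.

If $Q$ is $j$-terminal, $r<1$ and $y\in B_Q$, then $y\in D^j_{2r}\setminus D^j_{r/4}$. For fixed $y$ this allows only boundedly many radii. Finally, for the appropriate $y\in\{y_1,y_2\}$,
\[
\theta_Q^q\kappa_Q\le C\big(\theta(y,r)^q-\theta(y,8Kr)^q\big),\qquad\theta(y,r)\le\min(1,Ct_j),
\]
and these differences telescope. Integrating in $z$ proves all the assertions.
\end{proof}

\subsection{The flux out of a cone}
Call $Q$ \emph{conical} if $\kappa_Q\le\kappa_0$. Let $\kappa_0,\delta\to0$ and rescale to $r=1$. In the model, Bishop--Gromov is an equality up to radius $8K$ at the limit of the point $y$ defining $\kappa_Q$. So the balls of $Y$ about $y$ have measure $cs^2$ for $s\le8K$. Hence $y$ lies over an endpoint of $Y$, and $Y$ begins with $([0,8K),c\rho\,d\rho)$. We call $\{\rho=0\}$ the \emph{edge}. Limits of core points in $B(x,2K)$, such as $x$, have $\rho\le1$. Points converging to the edge are eventually core.

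For any $Q\in\T$ let
\[
U_Q=\{y\in B_Q:\theta(y,r)\ge(1+c_0)\theta(y,100Kr)\}.
\]
The same rigidity, applied at $y$ as $c_0,\delta\to0$, shows:
\begin{equation}\label{U}
\begin{gathered}
\text{if }y\in B_Q\setminus U_Q,\text{ then }(y,r)\text{ is core, and}\\
\text{every member of }\T_r\text{ centered in }B(y,2r)\text{ is conical.}
\end{gathered}
\end{equation}

In the next two lemmas $Q$ is conical, $r=1$, and volume is divided by $V(x,1)$. Put $\tau_Q^2=\kappa_Q+e_Q$. We write $O(\tau)$ for a quantity with $L^2$ norm at most $C\tau$, and $O_1(\tau)$ if its $W^{1,2}$ norm obeys this bound. Let
\[
\bar\gamma=\fint_{B_Q}\gamma=I+O(\delta),\qquad\tilde u=\bar\gamma^{-1/2}u,\qquad X_a=\nabla\tilde u^a,\qquad\Pi=\sum d\tilde u^a\otimes d\tilde u^a.
\]
By the Poincar\'e inequality, $\tilde\gamma_{ab}=\langle X_a,X_b\rangle=\delta_{ab}+O_1(\tau_Q)$ on $B_Q$.

\begin{lemma}\label{f}
There is a smooth $f=f_Q$ on $B_Q$, with $|\nabla f|\le C$ and $\Delta f=n-\tr\tilde\gamma$, which converges uniformly to $\rho^2/2$ as $\kappa_0,\delta\to0$. With $\tau=\tau_Q$ it satisfies
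\begin{gather*}
\nabla^2f=g-\Pi+O(\tau),\qquad\int_{B_Q}\Ric(\nabla f,\nabla f)\le C\tau^2,\\
X_af=O_1(\tau),\qquad|\nabla f|^2=2f+O_1(\tau).
\end{gather*}
If $Q'=(x',1)$ is conical and $d(x,x')\le100$, then $|\bar\gamma_Q-\bar\gamma_{Q'}|\le C(\tau_Q+\tau_{Q'})$ and $f_Q-f_{Q'}=O_1(\tau_Q+\tau_{Q'})$ on $B(x,K/2)$.
\end{lemma}

\begin{proof}
As in \cite{CJN,Xu}, solve $\Delta H=n$ on $B(y,4K)$ with boundary values $d_y^2/2$, where $y$ realizes $\kappa_Q$. By \eqref{L1} and \eqref{mean}, $\|H-d_y^2/2\|_{W^{1,1}}\le C\kappa_Q$. On $B(y,3K)$ we therefore have $|\nabla H|\le C$ and $\||\nabla H|^2-2H\|_{L^1}\le C\kappa_Q$. Bochner's formula reads
\[
\tfrac12\Delta(|\nabla H|^2-2H)=|\nabla^2H-g|^2+\Ric(\nabla H,\nabla H).
\]
A cutoff bounds the integral of the right side over $B_Q$ by $C\kappa_Q$.

Put $f=H-\frac12|\tilde u-z|^2+c$. The first two estimates follow, and they imply that $X_af$ and $|\nabla f|^2-2f$ have gradients $O(\tau)$ and $-2\sum(X_af)X_a+O(\tau)$, respectively. Choose $z\in\R^m$ so that the $X_af$ have mean zero, and then $c$ so that $|\nabla f|^2-2f$ has mean zero. The Poincar\'e inequality gives the other two estimates. In the model, $f$ is $\rho^2/2$ plus an affine function of $u$, and the normalizations force this affine function to vanish.

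Now let $\tau=\tau_Q+\tau_{Q'}$ and $w=f_Q-f_{Q'}$. The bound on $\bar\gamma_Q-\bar\gamma_{Q'}$ is the Poincar\'e inequality. Hence $\nabla^2w$ and $X_aw$ are $O(\tau)$. Suppose that $\|\nabla w\|_{L^2}/\tau$ is unbounded as $\kappa_0,\delta\to0$. Modulo constants, $w/\|\nabla w\|_{L^2}$ then subconverges to a harmonic function of $\rho$ alone. Its gradient has nonzero constant length, by the Poincar\'e inequality for $|\nabla w|$. But a harmonic function near $0$ in $([0,\infty),\rho\,d\rho)$ is constant. So $\nabla w=O(\tau)$, and $2w=|\nabla f_Q|^2-|\nabla f_{Q'}|^2+O(\tau)=O(\tau)$.
\end{proof}

Fix a smooth $\chi\ge0$ supported in $(6,7)$ with integral one, and put $A(s)=\int_s^\infty\chi-2s\chi(s)$. Then $A=1$ for $s\le6$, $A=0$ for $s\ge7$, and $A'=-3\chi-2s\chi'$. By the model and \eqref{U}, $A(f)=1$ on $B(x,2)$, and $\{f\ge5\}\subset U_Q$.

\begin{lemma}\label{flux}
Let $\eta\ge0$ be smooth and supported in $\bar B(u(x),4)$, with $\eta+|\nabla\eta|\le C$. Put $a=\int_{U_Q}\ee$. Then
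\[
\int_{B_Q}\eta(u)A(f)\ee\le\int_{B_Q}\sum_b\partial_b\eta(u)\langle T^b_Q,\nabla^2u\rangle+C\Omega(a,\tau_Q^2)+C\delta\int_{B(x,10)}|\nabla\gamma|.
\]
Here $T_Q^b$ is a fixed smooth tensorial function of $(\bar\gamma,f,\nabla f,du)$. It vanishes where $f\ge7$ and depends only on $du$ where $f\le6$.
\end{lemma}

\begin{proof}
Write $\tau=\tau_Q$ and $\eta=\eta(u)$. By the model, all integrands are supported in $B(x,10)$. Put $Y=X_{m+1}=\nabla f$. Let $\Gamma$ be the Gram matrix of $X_1,\dots,X_{m+1}$ and let $N$ be a unit vector orthogonal to them. We have $\Ein\ge-\frac12(\lambda_n-\lambda_{n-1})g$. The min--max principle gives
\[
\lambda_{n-2}\det\Gamma\le C\ee,\qquad\lambda_{n-1}\det\Gamma\le C(\ee+\Ric(Y,Y)).
\]
So (H) and Jensen's inequality imply
\begin{equation}\label{J}
J:=\int\eta\,\chi(f)\det\Gamma\,\Ein(N,N)\ge-C\Omega(a,\tau^2).
\end{equation}

We now compute $J$. Since $\Ein(N,N)$ is the sum of the sectional curvatures of the coordinate planes of $N^\perp$,
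\[
\det\Gamma\,\Ein(N,N)=\sum_{i<j,\ k<l}c_{ijkl}(\Gamma)R(X_i,X_j,X_l,X_k),
\]
where the $c_{ijkl}$ are signed minors of $\Gamma$. In each term $k\le m$. For $b\le m$ we have
\[
R(U,V,X_b,W)=(\nabla_U\nabla^2\tilde u^b)(V,W)-(\nabla_V\nabla^2\tilde u^b)(U,W).
\]
We integrate such terms by parts, using, for $S=\nabla^2\tilde u^b$,
\begin{equation}\label{parts}
\int\phi(\nabla_US)(V,W)=-\int\Big(\dv(\phi U)S(V,W)+\phi S(\nabla_UV,W)+\phi S(V,\nabla_UW)\Big).
\end{equation}
On the support of $\chi(f)$, the tensor $S$ has $L^2$ norm at most $C\sqrt a$.

Let $\Gamma_0=\operatorname{diag}(1,\dots,1,2f)$. Each $c_{ijkl}(\Gamma)-c_{ijkl}(\Gamma_0)$ is bounded and is $O_1(\tau)$. Each $\nabla X_i$ is a bounded tensor plus $O(\tau)$. By \eqref{parts}, replacing $\Gamma$ by $\Gamma_0$ changes $J$ by at most $C\tau\sqrt a$. The result is
\[
\int\eta\,\chi(f)\Big(\sum_{b\le m}R(Y,X_b,X_b,Y)+2f\sum_{b<c\le m}R(X_b,X_c,X_c,X_b)\Big).
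\]
Apply \eqref{parts} again, and collect into $T_Q$ all terms in which $\eta$ is differentiated. For $b\le m$ we have $\dv X_b=0$, while $X_bf$ and $\nabla_{X_b}X_i$ are $O(\tau)$. So the remaining terms with $U=X_b$ are at most $C\tau\sqrt a$ in absolute value. For $U=Y$ use
\[
\dv Y=2+O(\tau),\quad Yf=2f+O(\tau),\quad\nabla_YY=Y+O(\tau),\quad\nabla_YX_b=O(\tau).
\]
Up to the errors and terms just described, $J$ therefore equals
\[
-\int\eta\,(3\chi(f)+2f\chi'(f))\sum_b\nabla^2\tilde u^b(X_b,Y)=\frac12\int\eta\,\langle\nabla A(f),\nabla\tr\tilde\gamma\rangle.
\]
Replacing $\tr\tilde\gamma$ by $\tr\gamma$ costs $C\delta\int_{B(x,10)}|\nabla\gamma|$. The integral then becomes
\[
-\int\eta A(f)\ee-\frac12\int A(f)\langle\nabla\eta,\nabla\tr\gamma\rangle .
\]
Include the last term in $T_Q$ and compare with \eqref{J}, noting that $\tau\sqrt a\le\Omega(a,\tau^2)$.
\end{proof}

\subsection{Proof of lemma \ref{tail}}
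We first work on a manifold.

\emph{Step 1: summation at one scale.} Fix $j$. Call $Q\in\T_r^j$ \emph{regular} if it is not $j$-terminal and all members of $\T_r$ centered in $B(x,100r)$ are conical. Put
\[
(a_Q,b_Q)=\begin{cases}\big(\int_{U_Q}\ee,\ r^m\theta_Q\kappa_Q\big)&\text{if }Q\text{ is regular},\\(\E_Q,\ r^m\theta_Q)&\text{otherwise}.\end{cases}
\]
Let $\alpha^j_r,\beta^j_r,E^j_r$ be the sums of $a_Q,b_Q,\E_Q$ over $\T^j_r$. Lemma \ref{pack} gives
\begin{equation}\label{beta}
\sum_r\beta_r^j\le Ct_j.
\end{equation}

For conical $Q\in\T^j_r$ put $\zeta_Q(z)=\zeta(|z-u(x)|/r)$, where $\zeta$ is a cutoff equal to $1$ on $[0,3]$ and to $0$ on $[4,\infty)$. Put
\[
\eta_Q=\zeta_Q\Big/\ \Xi\Big(\sum\zeta_{Q'}\Big),
\]
summing over conical $Q'\in\T_r^j$ with $d(x,x')\le50r$. Here $\Xi\ge1/2$ is smooth and $\Xi(s)=s$ for $s\ge1$. Apply lemma \ref{flux} with $\eta_Q$, return to the original units, and sum.

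The left sides add up to at least $cE^j_r-C\alpha^j_r$. Indeed, $\eta_Q(u)A(f_Q/r^2)$ is at least $c$ on $B(x,2r)$ and is negative only in $U_Q$. Also, for regular $Q$, \eqref{U} shows that $B_Q\setminus U_Q$ is covered by the balls $B(x',2r)$ with $Q'\in\T^j_r$ conical.

Next consider the terms containing $T_Q$, at a point $y$ where one of them is nonzero. Let $\mathcal I$ be the set of conical $Q'\in\T^j_r$ with $d(x',y)\le20r$ and $|u(x')-u(y)|\le5r$. In the model all nearby centers lie within $r$ of the edge. Consequently every pair contributing at $y$ belongs to $\mathcal I$, and near $u(y)$ the functions $\eta_{Q'}$, $Q'\in\mathcal I$, have the common denominator $\Xi(\sum_{\mathcal I}\zeta_{Q'})$.

Suppose that a regular $Q$ contributes at $y$. A point close to the edge and lying almost over $u(y)$ is core. So it is within $r$ of the center of a conical member of $\T^j_r$. Hence $\sum_{\mathcal I}\eta_{Q'}=1$ near $u(y)$, and we may replace each $T_{Q'}$ by $T_{Q'}-T_Q$. This difference vanishes off $U_Q$, and it is $O(\tau_Q+\tau_{Q'})$ by lemma \ref{f}. If no regular pair contributes at $y$, we use instead $r^{-1}\int_{B_Q}|\nabla^2u|\le C\sqrt{a_Qb_Q}$, valid for $Q$ not regular. By Cauchy--Schwarz, the terms containing $T_Q$ total at most $C(\alpha^j_r(\beta^j_r+E^j_r))^{1/2}$. Thus
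\begin{equation}\label{onescale}
E^j_r\le C\alpha^j_r+C\Omega(\alpha^j_r,\beta^j_r+E^j_r)+\frac{C\delta}r\sum_{Q\in\T^j_r}\int_{B(x,10r)}|\nabla\gamma|.
\end{equation}
Since $\omega(0)=0$, we have $\Omega(\alpha,E)\le\epsilon E+C_\epsilon\alpha$ for every $\epsilon>0$. So $E^j_r$ can be removed from the right side.

\emph{Step 2: summation over scales.} Put $F_r=\sum_{Q\in\T_r}r^me_Q$. By lemma \ref{geom}(a), for $2r\le s\le1$ each center of $\T_r$ is within $s$ of the center of some $Q'\in\T_s$, and then $B_Q\subset B_{Q'}$. In particular $F_r\le CF_s$. Divide \eqref{onescale} by $t_j$ and sum over $j$. By \eqref{weights}, \eqref{grad} and lemma \ref{pack},
\begin{equation}\label{F}
F_r\le C\sum_j\frac{\alpha^j_r+\Omega(\alpha^j_r,\beta^j_r)}{t_j}+C\delta\Big(r+\sum_{r\le s\le1}\frac rsF_s\Big).
\end{equation}

We claim that each point $y$ lies in at most $C(j+1)$ of the domains of integration defining $a_Q$, $Q\in\T^j$. For terminal pairs this is lemma \ref{pack}. If $Q$ is neither terminal nor regular, it has a nonconical neighbor. The rigidity behind \eqref{U} applies to all centers in $B(y,2Kr)$, so $U_Q=B_Q$. Finally, if $y\in U_Q$, then $\theta(y,\cdot)$ drops by the factor $1+c_0$ on $[r,100Kr]$, while staying between $cv$ and $Ct_j$. This proves the claim.

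We also have $\int_{B(p,10K)}\ee\le Cv$. Hence, for dyadic $\sigma\le1$,
\[
\sum_{r\le\sigma}\alpha^j_r\le C(j+1)\,t_j\min(2^{-j},F_{2\sigma}),
\]
where $F_2:=1$. Combining this with \eqref{beta}, the first term of \eqref{F} has sum over $r\le\sigma$ at most
\begin{equation}\label{dini}
C\sum_j\omega\big((j+1)\min(2^{-j},F_{2\sigma})\big).
\end{equation}
The Dini condition gives $\sum_j\omega((j+1)2^{-j})<\infty$. Take $\sigma=1$ and absorb the last term of \eqref{F}, using that $\delta$ is small. We obtain
\begin{equation}\label{sumF}
\sum_rF_r\le C,\qquad\text{and hence}\qquad F_r\le\frac C{1+|\log r|}.
\end{equation}
Now \eqref{dini} tends to zero uniformly as $\sigma\to0$, by dominated convergence. Summing \eqref{F} over $r\le\sigma$ and absorbing once more, we find that $\sum_{r\le\sigma}F_r\to0$ at a rate depending only on $n,\omega$.

\emph{Step 3: conclusion.} Let $y\in D_r$. If $(y,r)$ is core, then $y\in B_Q$ for some $Q\in\T_r$. Otherwise let $s\le1$ be the largest dyadic radius with $(y,s)$ interior. Then $s=1$, or $y\in B_Q$ for some $Q\in\T_{2s}$. The Frostman bound at radius $r$ and lemma \ref{geom}(b) therefore give
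\[
\int_{\{x:\,(x,r)\text{ admissible}\}}e(x,r)\,d\nu\le C\int_{D_r}\frac{\ee(y)}{\theta(y,r)}\,dy\le Cr^{1/2}+C\sum_{r\le s\le1}\Big(\frac rs\Big)^{1/2}F_s.
\]
By step 2, the sum of the right side over $r\le\sigma$ tends to zero uniformly with $\sigma$.

Let $x\notin G(u)$ and $h(x,\sigma)<\delta'$, where $\delta'\ll\delta$. Let $s$ be the largest dyadic radius at most $1$ with $h(x,s)>\delta$. Then $s>r(x)$, and $s<\sigma$ by \eqref{up}. The pairs $(x,r)$ with $r>s$ are admissible, and \eqref{wolff} gives $\sum_{s<r\le\sigma}e(x,r)\ge c\delta$. Chebyshev's inequality proves the lemma for manifolds.

For points with $s\ge s_0$, this argument uses the Frostman bound only at radii at least $s_0$. Given a chart on $X\in\X$, approximate it by charts on manifolds and transfer $\nu$ by Gromov--Hausdorff approximations. For large indices the transferred measures obey the Frostman bound above $s_0$, up to a factor $2^m$, and $r(x)<s_0$ on the unit ball. The conditions $h(x,\sigma)<\delta'$ and $h(x,s)>\delta$ are open, so the estimate passes to the limit. Now let $s_0\to0$. \qed

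\subsection{Linear estimates on noncollapsed balls}
The next lemma is a version for vector fields of an estimate in \cite[Sections 5 and 7]{Xu}. We deduce it from (A).

\begin{lemma}\label{frame}
For $L\ge1$ there are $\epsilon,c,C>0$, depending on $n,L$, with the following property. Suppose that $\Ric\ge0$ on $B(x,2)$ and $\theta(x,2)\ge1-\epsilon$. Let $X_1,\dots,X_n$ be smooth vector fields on $B(x,1)$, bounded by $L$, with mean Gram matrix at least $L^{-1}I$. Then
\[
\mu(B(x,c))\le C\A,\qquad\A=\int_{B(x,1)}\sum_i\big(|\nabla X_i|^2+\Ric(X_i,X_i)\big).
\]
\end{lemma}

\begin{proof}
By (A) we may assume that $\A$ is small. We may also assume that the mean Gram matrix is $I$. All the balls below are almost Euclidean.

\emph{Step 1: a Poincar\'e lemma.} For a $1$-form $\alpha$ put $a(y,s)=\inf_\phi\|\alpha-d\phi\|_{L^2(B(y,s))}$. First,
\[
a(y,2s)\le C\sup_{z\in B(y,Cs)}a(z,s/100).
\]
To see this, call the supremum $\bar a$. Place points at the vertices of a cubical lattice of mesh $s/C$, in a cube containing the Euclidean model of $B(y,2s)$, and take minimizing functions on the balls of radius $s/100$ about them. Neighboring functions differ by constants, up to $L^2$ errors $Cs\bar a$. Around each lattice square these constants sum to zero, up to the same error. Summing along lattice paths, we can normalize the functions so that neighbors differ by at most $Cs\bar a$ in $L^2$. A partition of unity glues them.

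Second, for every $\eta>0$ and small enough $\epsilon$,
\[
a(y,s)\le\eta\,a(y,2s)+C_\eta s\|d\alpha\|_{L^2(B(y,2s))}.
\]
Otherwise, rescale to $s=1$ and subtract the minimizer on $B(y,2)$. We obtain coclosed forms $\alpha$ of unit norm, with $d\alpha\to0$ and $a(y,1)\ge\eta$, on balls converging to Euclidean balls. Bochner's formula bounds them in $W^{1,2}(B(y,3/2))$. Let $w^i$ be harmonic functions converging to the coordinates. The functions $\langle\alpha,dw^i\rangle$ are bounded in $W^{1,1}\cap L^{2n/(n-2)}$, so they subconverge in $L^2_{loc}$. Testing $d\alpha$ against $\phi(w)\,dw^i\wedge dw^j$, and using $\nabla^2w\to0$ in $L^2$, shows that the limits form a closed Euclidean $1$-form $d\psi$. Composing smooth approximations of $\psi$ with $w$ gives $a(y,1)\to0$, a contradiction.

Fixing $\eta$ small and iterating the two inequalities gives $a(x,c)\le C\|d\alpha\|_{L^2(B(x,1))}$.

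\emph{Step 2: coordinates.} Step 1 gives functions $w^i$ with $\|\nabla w^i-X_i\|^2_{L^2}\le C\A$. Since $\|\dv X_i\|_{L^2}^2\le C\A$, their harmonic replacements satisfy the same bound. Apply Bochner's formula with a cutoff to $\nabla w^i-X_i$, and rescale by a fixed factor. We obtain a harmonic map $w:B(x,4)\to\R^n$ whose Gram matrix $\Gamma$ satisfies
\[
\int_{B(x,4)}\big(|\Gamma-I|^2+\Delta\tr\Gamma\big)\le C\A.
\]
Write $\Gamma=\Gamma_0-P$, with $\Gamma_0$ the harmonic replacement. Then $P\ge0$, $\int\tr P\le C\A$, and $|\Gamma_0-I|\le C\sqrt\A$ on $B(x,3)$. Put $k=2n+2$ and $s_*=16^{-k}$. By Fubini's theorem there is $y\in B(x,s_*/4)$ with $\int d_y^{2-n}\tr P\le C\A$. After an affine change we may assume that $w(y)=0$ and $\Gamma_0(y)=I$.

\emph{Step 3: the volume deficit.} Put $D(s)=1-\theta(y,s)$. Fix $s\in[s_*,1/2]$ and abbreviate $D=D(2s)$. Let $q=\tr\Gamma_0-n$ and $H=|w|^2-d_y^2$. Since $\Gamma\le\Gamma_0$, we have $H\le C\sqrt\A$. Also $\Delta H=2(q-\tr P+\pi_y)$. Applying \eqref{mean} to $1$, $q$ and $H$ gives, for $t\le s$,
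\begin{equation}\label{means}
|I_t(q)|\le C\sqrt\A D,\qquad I_t(H)\ge-C\A-C\sqrt\A D.
\end{equation}
Hence $\|H\|_{L^1(B(y,s))}\le C\sqrt\A$. As $H$ is Lipschitz, $|H|\le C\A^{1/k}$ on $B=B(y,s/2)$. Write $H=H'+H''$, where $\Delta H'=2q$ and $H''\in W_0^{1,2}(B(y,s))$. By \eqref{L1}, $\|H''\|_{L^1}\le C(\A+D)$, so $|H'|\le C(\sqrt\A+D)$ on $B$. Thus
\[
\int_BH^2=\int_BHH'+\int_BHH''\le C(\A+\A^{1/k}D).
\]

Let $\Phi(t)=(s^2/16-t)_+^3$. The almost splitting map $w$ is an almost isometric homeomorphism onto its image, so $w(B)\supset B(0,s/4)$; see \cite{CJN} or \cite[Theorem 3.1]{Xu}. Its Jacobian is at most $\sqrt{\det\Gamma_0}\le1+q/2+C\A$. The area formula and Taylor's formula give
\begin{align*}
\int_{\R^n}\Phi(|z|^2)&\le\int_B\Phi(|w|^2)(1+q/2)+C\A\\
&\le\int_B\Big(\Phi(d_y^2)(1+q/2)+\Phi'(d_y^2)H+CH^2\Big)+C\A\\
&\le\int_B\Phi(d_y^2)+C(\A+\A^{1/k}D).
\end{align*}
The last line uses \eqref{means} and the fact that $\Phi$ and $-\Phi'$ are nonincreasing. On the other hand, $\int_{\R^n}\Phi(|z|^2)-\int_B\Phi(d_y^2)\ge cD(s/8)$. Therefore $D(s/8)\le C\A+C\A^{1/k}D(2s)$. Iterating $k$ times gives $D(s_*)\le C\A$, and (A) completes the proof.
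\end{proof}

\begin{lemma}\label{linear}
For $L\ge1$ there is $\eta_0(n,L)>0$ with the following property. Suppose that $\Ric\ge-g$, that \textup{(H)} holds on $B(x,2)$, and that $\theta(x,1)\ge v_0>0$. Let $w:B(x,1)\to\R^{n-1}$ be smooth, with $|dw|\le L$ and mean Gram matrix at least $L^{-1}I$. If
\[
|\nabla^2w|^2\le\eta_0^2+\ff,\qquad\sum_a\Ric(\nabla w^a,\nabla w^a)\le\ff,
\]
then $\mu(B(x,1/4))\le C(n,\omega,L,v_0)\int_{B(x,1)}\ff$.
\end{lemma}

\begin{proof}
By (A) we may assume that $\int\ff$ is small. Let $\Gamma$ be the Gram matrix. By the Poincar\'e inequality, on $B(x,1/2)$ it differs from its mean by at most $C(n,L)(\eta_0+\mathcal M\sqrt\ff)$, where $\mathcal M$ is the maximal operator. Let $D\subset B(x,1/2)$ be the open set where $\Gamma$ has an eigenvalue below $1/(2L)$. For small $\eta_0(n,L)$ we get $\Vol D\le C\int\ff$. Off $D$ we have $\Scal\le C\lambda_{n-1}\le C\ff$.

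For $y\in D\cap B(x,1/4)$, let $s\le1/4$ be the largest radius with $\fint_{B(y,s)}(1_D+\ff)\ge1/2$. These radii tend to zero uniformly with $\int\ff$. On larger concentric balls, $\ff$ has mean at most $1/2$ and $D$ fills at most half the volume. So, as $\int\ff\to0$, the spaces rescaled by $1/s$ subconverge to a noncollapsed limit with Euclidean volume growth which splits off $\R^{n-1}$. By (B) it is $\R^n$.

Thus, for a large fixed $R$, the ball $B(y,Rs)$ is almost Euclidean, and in particular orientable. Apply lemma \ref{frame} there to the $\nabla w^a$ and their cross product $X_n$. We have $|\nabla X_n|\le C|\nabla^2w|$ and $\Ric(X_n,X_n)\le C\lambda_{n-1}\det\Gamma\le C\ff$. Hence
\[
\mu(B(y,5s))\le CV(y,s)\le C\int_{B(y,s)}(1_D+\ff).
\]
Summing over a Vitali subfamily proves the lemma.
\end{proof}

\subsection{Proof of lemma \ref{goodset}}
The final constants may now depend on $\delta$. If $r(x)=1$ for some $x\in B(p,1)$, the lemma follows from (A). Otherwise $(x,2r(x))$ is admissible for every $x\in G(u)$.

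First consider the points for which this pair is core. By Vitali's lemma, choose disjoint balls $\bar B(x_i,2K_0r(x_i))$ whose fivefold dilates cover them. By lemma \ref{geom}(c), the balls $B(u(x_i),2r(x_i))$ overlap at most twice. So $\sum r(x_i)^m\le C$, and (A) bounds the $\mu$-measure of these points.

For each remaining point $x$, let $r\le1$ be the largest dyadic radius with $(x,r)$ interior. If $r<1$, then $x$ is within $2r$ of the center of some $Q\in\T_{2r}$; assign $x$ to a set $G_Q$. We claim that
\begin{equation}\label{claim}
\mu(G_Q)\le Cr^m\theta_Q^{1/2}(\kappa_Q+e_Q).
\end{equation}
Lemma \ref{pack} and \eqref{sumF} bound the sum of the right sides. The argument below for nonconical $Q$ also bounds the measure of the points with $r=1$. So the claim proves the lemma.

Let $\sigma_0$ be small and dyadic. Cover $G_Q$ by boundedly many balls $B(x_0,\sigma_0r)$ with $x_0\in G_Q$, and rescale so that $\sigma_0r=1$. If $\sigma_0\to0$, and $\kappa_0,\delta\to0$ fast enough, the rescaled spaces converge to $\R^{m+1}$. We choose a function $F$ on $B(x_0,8)$ which converges, up to a constant, to the last coordinate:
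\begin{itemize}
\item if $Q$ is conical, put $\ell=(2f_Q(x_0))^{-1/2}\le2\sigma_0$ and $F=\ell f_Q$;
\item otherwise, put $\ell=0$ and take $F$ harmonic.
\end{itemize}
In both cases $|\Delta F|\le C(n)\sigma_0$. Put
\[
\ff=\ee+|\nabla^2F-\ell(g-\Pi)|^2+\Ric(\nabla F,\nabla F).
\]
Then
\begin{equation}\label{ffbound}
\fint_{B(x_0,2)}\ff\le C(\kappa_Q+e_Q).
\end{equation}
This follows from lemma \ref{f} in the first case, and from Bochner's formula and $\kappa_Q>\kappa_0$ in the second.

For $x\in G_Q\cap B(x_0,1)$ let $s_x=\min(1,2r(x))$ in the new units. Then $\theta(x,s_x)\ge c\delta$, and lemma \ref{geom}(b) gives $s_x\ge c\theta_Q^2$. We control $F$ down to this scale by a transformation argument in the spirit of \cite{CN}. Put
\[
N(s)^2=\min_{\xi\in\R^m}\fint_{B(x,s)}|\nabla(F-\xi\cdot u)|^2.
\]
We show that, for small $\sigma_0$,
\begin{equation}\label{three}
N(s/2)\ge2^{-1/8}N(s)\qquad\text{for dyadic }s\in[s_x,1].
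\end{equation}
Both $N(1)$ and $N(1/2)$ are close to $1$, so this holds for $s=1$. Suppose that it holds down to $s$ and fails at $s/2\ge s_x$, along a sequence with $\sigma_0\to0$. Then $N(s)\ge s^{1/8}/2$, so $s|\Delta F|/N(s)\to0$. By lemma \ref{geom}(a), the model at scale $s$ is $\R^{m+1}$. The normalized minimizers $F-\xi\cdot u$ subconverge to a harmonic function on its unit ball, for which
\[
N(1)\le1,\qquad N(1/2)\ge2^{-1/8},\qquad N(1/4)\le2^{-1/8}N(1/2).
\]
But for a Euclidean harmonic function, $N(t)^2=\sum_{k\ge0}a_kt^{2k}$ with $a_k\ge0$. Equality in Cauchy--Schwarz forces $N(t)=t^{1/8}$, which is impossible. This proves \eqref{three}. In particular $N(s_x)^{-2}\le C\theta_Q^{-1/2}$.

Let $w=(u,(F-\xi\cdot u)/N(s_x))$, where $\xi$ is the minimizer at $s_x$; it is bounded. By \eqref{three} and the gradient estimate, $w$ satisfies the gradient and Gram matrix hypotheses of lemma \ref{linear} on $B(x,s_x/2)$, with $L=L(n)$. Since $s_x\ell/N(s_x)\le4\sigma_0$, the term $\ell(g-\Pi)$ is covered by $\eta_0$ when $\sigma_0$ is small. This choice is independent of $\delta$, because $\eta_0$ does not depend on $v_0$. We conclude that
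\[
\mu(B(x,s_x/8))\le C\theta_Q^{-1/2}\int_{B(x,s_x)}\ff.
\]

If $B(x,s_x)$ meets $B(x',s_{x'})$ and $s_{x'}<s_x$, lemma \ref{geom}(b) gives
\[
\delta\ge\theta(x',s_{x'})\ge c(s_x/s_{x'})^{1/2}\delta .
\]
So intersecting balls have comparable radii. There is therefore a subfamily for which the balls $B(x,s_x/8)$ cover and the balls $B(x,s_x)$ have bounded overlap. Summing and using \eqref{ffbound} proves \eqref{claim}. \qed

\subsection{Proof of lemma \ref{example}}
Like \cite{HZ}, we use a doubly warped metric. Replacing $\omega$ by $\min(\omega,1)$, we may assume that $\omega\le1$. Concavity and the failure of the Dini condition imply $\omega(x)/x\to\infty$ as $x\to0$. Fix $\epsilon>0$ with $x\le\omega(x)/4$ on $[0,\epsilon]$. For $A\ge1$ put $x(A)=\epsilon A^{-2}$, and choose a smooth $k(A)$ with $\omega(x)/8\le k\le\omega(x)/4$.

For large $A_1$ put $B(A)=\epsilon(1/A-1/A_1)$. Choose a smooth function $P\ge2AB/k$ on $[1,A_1)$, with equality on $[1,A_1-1]$ and with $P=(A_1-A)\log^2(A_1-A)$ near $A_1$. For $t\le0$ solve
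\[
\dot A=-P(A),\qquad\dot a=Aa,\qquad\dot b=-Bb,\qquad A(0)=a(0)=b(0)=1.
\]
The function $A$ reaches $A_1$ at a finite time $t_1<0$, near which $A_1-A=e^{-1/(t-t_1)}$. It continues smoothly as a constant. For $t\le t_1$ the function $b$ is a constant $L$, and
\[
\log L=\int_1^{A_1}\frac BP\,dA\ge\int_1^{A_1-1}\frac{\omega(\epsilon A^{-2})}{16A}\,dA\longrightarrow\infty\qquad\text{as }A_1\to\infty.
\]
Also $b\le A$, because $B/P\le k/(2A)$. Put $v=L/A_1\le1$ and
\[
g=a^2b^2dt^2+v^2a^2d\vartheta^2+b^2dz^2,\qquad\vartheta\in\R/2\pi\mathbb Z,\quad z\in\R/\mathbb Z.
\]
For $t\le t_1$ this is a punctured flat disc times a circle. So it completes to a smooth solid torus $W$. Its diameter is bounded, because $\int ab\,dt\le\int\dot a\,dt=1$ and the boundary torus has bounded diameter.

The Ricci eigenvalues in the directions $z,\vartheta,t$ are $(ab)^{-2}$ times
\[
\dot B=xP,\qquad-\dot A=P,\qquad-\dot A+\dot B-2AB=(1+x-k')P,
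\]
where $0\le k'\le k$. The first is the smallest, and the other two are at least $3P/4$. They differ by $|x-k'|P\le\omega(x)P/4\le\Omega(xP,3P/4)$. Hence (H) holds on $W$. Moreover
\[
\mu(W)\ge2\pi v\int P\,dt=2\pi(L-v)\longrightarrow\infty.
\]
Near $t=0$ the functions $a,b$ converge smoothly as $A_1\to\infty$. Extend them to $t\ge0$, constant for $t\ge1$, with uniform $C^2$ bounds and a uniform positive lower bound. The resulting metrics are complete. Their curvature does not depend on $v$, so it is uniformly bounded off $W$. \qed

\begin{thebibliography}{99}

\bibitem{AH} L. Ambrosio, S. Honda. \textit{Local spectral convergence in $\RCD^*(K,N)$ spaces}. Nonlinear Anal. 177 (2018), 1--23.

\bibitem{ABS} G. Antonelli, E. Bru\`e, D. Semola. \textit{Volume bounds for the quantitative singular strata of non collapsed RCD metric measure spaces}. Anal. Geom. Metr. Spaces 7 (2019), 158--178.

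\bibitem{CC} J. Cheeger, T. Colding. \textit{On the structure of spaces with Ricci curvature bounded below. I}. J. Differential Geom. 46 (1997), 406--480.

\bibitem{CJN} J. Cheeger, W. Jiang, A. Naber. \textit{Rectifiability of singular sets of noncollapsed limit spaces with Ricci curvature bounded below}. Ann. of Math. 193 (2021), 407--538.

\bibitem{CN} J. Cheeger, A. Naber. \textit{Regularity of Einstein manifolds and the codimension 4 conjecture}. Ann. of Math. 182 (2015), 1093--1165.

\bibitem{Cheng} H. Cheng. \textit{Unbounded normalized scalar curvature integrals in dimension four}. arXiv:2609.10323.

\bibitem{CM} T. Colding, W. Minicozzi. \textit{Ricci curvature and monotonicity for harmonic functions}. Calc. Var. Partial Differential Equations 49 (2014), 1045--1059.

\bibitem{Gigli} N. Gigli. \textit{The splitting theorem in non-smooth context}. arXiv:1302.5555.

\bibitem{GV} N. Gigli, I. Y. Violo. \textit{Monotonicity formulas for harmonic functions in $\RCD(0,N)$ spaces}. arXiv:2101.03331.

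\bibitem{HZ} T. Hao, J. Zhu. \textit{A counterexample to Yau's conjectured asymptotic scalar-curvature integral bound}. arXiv:2609.06533.

\bibitem{HHL} X. Hu, Z. Huang, Y. Liu. \textit{Scalar curvature distribution, collapse and mixed tangent cones under lower Ricci bounds}. arXiv:2612.27162.

\bibitem{JL} W. Jiang, G. Liu. \textit{An $L^1$ bound for Ricci curvature on K\"ahler manifolds}. arXiv:2610.28142.

\bibitem{KL} Y. Kitabeppu, S. Lakzian. \textit{Characterization of low dimensional $\RCD^*(K,N)$ spaces}. Anal. Geom. Metr. Spaces 4 (2016), 187--215.

\bibitem{Mat} P. Mattila. \textit{Geometry of Sets and Measures in Euclidean Spaces}. Cambridge University Press, 1995.

\bibitem{MN} A. Mondino, A. Naber. \textit{Structure theory of metric measure spaces with lower Ricci curvature bounds}. J. Eur. Math. Soc. 21 (2019), 1809--1854.

\bibitem{Naber} A. Naber. \textit{Conjectures and open questions on the structure and regularity of spaces with lower Ricci curvature bounds}. SIGMA 16 (2020), 104.

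\bibitem{Pet} A. Petrunin. \textit{An upper bound for the curvature integral}. St. Petersburg Math. J. 20 (2009), 255--265.

\bibitem{Smith} M. Smith. \textit{Integral Ricci curvature bounds for possibly collapsed spaces with Ricci curvature bounded from below}. arXiv:1707.02031.

\bibitem{Xu2} G. Xu. \textit{Integral of scalar curvature under volume collapse}. arXiv:2609.10160.

\bibitem{Xu} G. Xu. \textit{Integral of scalar curvature under volume non-collapse}. arXiv:2612.20365.

\bibitem{Yau} S.-T. Yau. \textit{Open problems in geometry}. In: Chern, a Great Geometer of the Twentieth Century, International Press, 1992, 275--319.

\end{thebibliography}
\end{document}
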